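\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}

\numberwithin{equation}{section}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Mixed local and nonlocal filtration equations]
{A sharp continuity theorem for mixed local and nonlocal parabolic equations with a general nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mixed local and nonlocal parabolic equations of $p$-Laplace type with measurable coefficients, in which the time derivative acts on $v$ and the diffusion acts on $u=\varphi(v)$. Here $\varphi$ is any nondecreasing function that is H\"older continuous with exponent $m\in(0,1]$. We show that $u$ is continuous for all bounded weak solutions of all such equations if and only if $m(p-1)\geq 1-\frac pN$. The case $p=2$, $m=1$ with no nonlocal term settles the continuity problem for an arbitrary coercive graph and measurable coefficients, which was left open by DiBenedetto and Vespri. The proof combines a blow-up argument with a substitute for the weak Harnack inequality that needs no intrinsic scaling. Below the threshold we give explicit discontinuous solutions.
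\end{abstract}

\maketitle

\section{Introduction}
This article is concerned with the continuity of bounded weak solutions of the mixed local and nonlocal parabolic equation
\begin{equation}\label{Problem}
\partial_t v+\mathcal{L}u=\dv\mathcal A(x,t,u,\nabla u)+f,\qquad u=\varphi(v)\qquad\text{in }\Om\times(0,T),
\end{equation}
where $\Om\subset\R^N$ is open, $N\geq2$ and $f$ is bounded. We fix $1<p<\infty$, $0<s<1$, $0<m\leq1$ and $\Lambda\geq1$. The nonlocal operator is
\[
\mathcal{L}u(x,t)=\text{P.V.}\int_{\R^N}|u(x,t)-u(y,t)|^{p-2}\big(u(x,t)-u(y,t)\big)K(x,y,t)\,dy,
\]
with a measurable kernel satisfying
\begin{equation}\label{kernel}
0\leq K(x,y,t)=K(y,x,t)\leq\frac{\Lambda}{|x-y|^{N+sp}}.
\end{equation}
In particular, $K=0$ is allowed. The flux $F=\mathcal A(x,t,u,\nabla u)$ is only assumed to be measurable and to satisfy
\begin{equation}\label{structure}
|\nabla u|^p+|F|^{p'}\leq\Lambda\,F\cdot\nabla u,\qquad p'=\frac p{p-1}.
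\end{equation}
Up to the values of the constants, this is equivalent to the usual conditions $F\cdot\nabla u\geq c|\nabla u|^p$ and $|F|\leq C|\nabla u|^{p-1}$. Finally, $\varphi:\R\to\R$ is any function with
\begin{equation}\label{phi}
0\leq\varphi(b)-\varphi(a)\leq\Lambda(b-a)^m\quad\text{whenever }a<b.
\end{equation}
For $p=2$ the prototype is the mixed filtration equation
\begin{equation}\label{proto}
\partial_t v+(-\Delta)^s\varphi(v)=\Delta\varphi(v),
\end{equation}
see del Teso-Endal-Jakobsen \cite{dTEJ} for its well-posedness. It covers porous medium flow, fast diffusion and phase transitions. In the last case $v$ is the enthalpy and $u$ is the temperature. Each interval on which $\varphi$ is constant, that is, each jump of the graph $\beta=\varphi^{-1}$, represents a latent heat.

For the linear mixed equation, Garain-Kinnunen \cite{GK1} obtained a weak Harnack inequality by Moser's method. Harnack and H\"older estimates were proved with probabilistic tools by Chen-Kumagai \cite{CK}. For optimal tail terms, see Kassmann-Weidner \cite{KW} in the nonlocal case and Kar \cite{Kar} in the mixed case. Mixed equations of $p$-Laplace and doubly nonlinear type are treated by Garain-Kinnunen \cite{GK2}, Fang-Shang-Zhang \cite{FSZ} and Nakamura \cite{Nak}. Recent Harnack estimates for their nonlocal counterparts are due to Prasad \cite{Pra} and Savchenko-Skrypnik-Yevgenieva \cite{SSY}. In all of these works $\varphi$ is a power, and the resulting scaling dictates the shape of the cylinders. For nonlocal equations with one singular value of a more general type, see Athanasopoulos-Caffarelli \cite{AC} and de Pablo-Quir\'os-Rodr\'iguez \cite{dPQR}.

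For a general $\varphi$ there is no such scaling, and continuity is an old problem already when $K=0$. A single singularity of $\beta$ was handled for $p=2$ by Caffarelli-Evans \cite{CE}, DiBenedetto \cite{DB}, Sacks \cite{Sacks} and Ziemer \cite{Zie}, and for $p>2$ by Urbano \cite{Urb} and Baroni-Kuusi-Urbano \cite{BKU}. DiBenedetto-Vespri \cite{DV} considered $p=2$ and an arbitrary coercive maximal monotone graph, which amounts to $m=1$. They proved continuity for general operators when $N=2$. For $N\geq3$ they proved it for the Laplacian, by means of radial comparison functions, and left the case of measurable coefficients open; see also \cite{DUV}. The closest earlier results that we know of are those of Gianazza-Liao \cite{GL,GL3}, who treat $p$-Laplace type diffusion with $p>\frac{2N}{N+1}$ and graphs with finitely many jumps.

We prove that $u$ is continuous for every $\varphi$ in \eqref{phi}, with a modulus of continuity independent of $\varphi$, provided that
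\begin{equation}\label{range}
m(p-1)\geq1-\frac pN
\end{equation}
(Theorem \ref{mainthm}). Thus $\beta$ may have a dense set of jumps or a Cantor part, and slow and fast diffusion may alternate at arbitrarily fine scales. The theorem holds for every bounded weak solution, with no assumption on time derivatives or on approximation by regular solutions. As far as we know, it is new both for \eqref{proto} and for $K=0$. We also show that the conclusion is false whenever \eqref{range} fails (Theorem \ref{sharpthm}). This is in contrast to the parabolic $p$-Laplace equation, whose bounded solutions are continuous for every $p>1$, see Chen-DiBenedetto \cite{CD}. Our modulus of continuity is obtained by compactness and is not explicit.

The argument goes as follows. Blowing up at a discontinuity removes the nonlocal term and produces an entire solution that attains both its infimum and its supremum at one point (Lemma \ref{compact}). The latent heat stored at an extreme value is monotone in time (Lemma \ref{ice}), which allows us to discard it. The main step is a positivity result (Lemma \ref{positivity}) that takes the place of the weak Harnack inequality. As in Moser \cite{Moser} and in \cite{GK1}, we test with negative powers of the solution. However, we use the resulting estimates only at times when the energy is almost nondecreasing, so that they become elliptic. This device is taken from \cite{CD}. The lack of scaling causes a loss of a power of the level. We reduce this loss to a logarithm with an exponential weight of Agmon type (Lemma \ref{agmon}), and then show that for every $\varphi$ the sublevel sets shrink fast enough to compensate for it. Condition \eqref{range} is used only to exclude extinction in finite time (Lemma \ref{mass}).

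\section{Preliminaries and main results}
We write $a_\pm=\max\{\pm a,0\}$ and $dz=dx\,dt$. For $z_0=(x_0,t_0)$ and $r>0$, let
\[
Q_r(z_0)=B_r(x_0)\times(t_0-r^p,t_0+r^p),\qquad Q_r^-(z_0)=B_r(x_0)\times(t_0-r^p,t_0).
\]
A center at the origin is omitted. The semicontinuous envelopes of $u$ are
\[
u_*(z)=\lim_{r\to0}\essinf_{Q_r(z)}u\quad\text{and}\quad u^*(z)=\lim_{r\to0}\esssup_{Q_r(z)}u.
\]
The letters $c$ and $C$ stand for positive constants, which depend only on $N,p,s,m,\Lambda$ unless we say otherwise.

\begin{Definition}\label{wksoldef}
Let $I$ be an open interval, $u\in L^\infty(\R^N\times I)$ and $v\in L^\infty(\Om\times I)$. The pair $(u,v)$ is a weak solution of \eqref{Problem} in $\Om\times I$ with flux $F$, if $\nabla u\in L^p_{\mathrm{loc}}(\Om\times I)$, the relations $u=\varphi(v)$ and \eqref{structure} hold almost everywhere in $\Om\times I$, and
\begin{equation}\label{wksol}
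\iint\big(-v\,\partial_t\phi+F\cdot\nabla\phi-f\phi\big)\,dz+\int_I\E_t(u,\phi)\,dt=0
\end{equation}
for every $\phi\in C_c^\infty(\Om\times I)$. Here, with the time variable of $u$ and $\phi$ suppressed,
\[
\E_t(u,\phi)=\frac12\int_{\R^N}\int_{\R^N}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)\big(\phi(x)-\phi(y)\big)K(x,y,t)\,dx\,dy.
\]
An entire solution is a weak solution in $\R^{N+1}$ with $K=0$ and $f=0$.
\end{Definition}

We always take $\Lambda$ so large that
\begin{equation}\label{bounds}
|u|\leq\Lambda,\qquad|v|\leq\Lambda,\qquad|f|\leq\Lambda.
\end{equation}
Let $B$ be a ball with $2B\Subset\Om$, and let $K\leq\kappa|x-y|^{-N-sp}$. H\"older's inequality and the embedding of $W^{1,p}(2B)$ into $W^{s,p}(2B)$, see \cite[Proposition 2.2]{DPV}, give
\begin{equation}\label{Ebound}
|\E_t(u,\phi)|\leq C(B)\,\kappa\,\big(1+\|\nabla u(\cdot,t)\|_{L^p(2B)}\big)^{p-1}\|\nabla\phi\|_{L^p(B)}
\quad\text{for }\phi\in W_0^{1,p}(B).
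\end{equation}
Hence \eqref{wksol} is meaningful. Moreover, $t\mapsto\int v(x,t)\phi(x)\,dx$ has a locally absolutely continuous representative for every Lipschitz function $\phi$ with compact support in $\Om$. We always use this representative.

\begin{Remark}\label{scaling}
The change of variables $(x,t)\mapsto(x_0+Rx,t_0+R^pt)$ preserves $\varphi$ and \eqref{structure}. It multiplies the bounds for $K$ and $f$ by $R^{p-sp}$ and $R^p$, respectively. Thus our assumptions are preserved if $R\leq1$, and for entire solutions they are preserved for every $R>0$. They are also preserved when $(u,v)$ is replaced by $(-u,-v)$ and $\varphi(\ell)$ by $-\varphi(-\ell)$. Constants may be added to $u$ and $v$ at the cost of translating the graph of $\varphi$ and enlarging $\Lambda$.
\end{Remark}

Our main result reads as follows.

\begin{Theorem}\label{mainthm}
Assume that $m(p-1)\geq1-\frac pN$. There is a function $\omega:(0,1]\to[0,\infty)$, depending only on $N,p,s,m,\Lambda$, with $\omega(r)\to0$ as $r\to0$ and with the following property. If \eqref{kernel}, \eqref{structure}, \eqref{phi} and \eqref{bounds} hold and $(u,v)$ is a weak solution of \eqref{Problem} in $Q_R(z_0)$, $0<R\leq1$, then
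\[
\essosc_{Q_r(z_0)}u\leq\omega\Big(\frac rR\Big)\quad\text{for every }0<r\leq R.
\]
In particular, for every weak solution of \eqref{Problem}, the function $u$ has a representative that is continuous in $\Om\times(0,T)$.
\end{Theorem}

The choice $m=1$ and $\varphi=\beta^{-1}$ gives the next statement. For $p=2$ and $K=0$ it solves the problem from \cite{DV}.

\begin{Corollary}\label{maincor}
Let $p\geq\frac{2N}{N+1}$, and let $\beta$ be a maximal monotone graph with domain $\R$ such that $\beta(b)-\beta(a)\geq c_0(b-a)$ for all $a<b$, where $c_0>0$. Under \eqref{kernel} and \eqref{structure}, every bounded weak solution $u$ of
\[
\partial_t\beta(u)+\mathcal Lu-\dv\mathcal A(x,t,u,\nabla u)\ni0\quad\text{in }\Om\times(0,T)
\]
is continuous in $\Om\times(0,T)$.
\end{Corollary}

\begin{Remark}
Global boundedness of $u$ may be replaced by local boundedness and the tail condition $\esssup_t\int_{\R^N}|u(y,t)|^{p-1}(1+|y|)^{-N-sp}\,dy<\infty$. Indeed, if $2B\Subset\Om$, then setting $u=0$ outside $2B$ changes the equation in $B$ only by a bounded source term.
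\end{Remark}

The range in Theorem \ref{mainthm} cannot be enlarged.

\begin{Theorem}\label{sharpthm}
Assume that $m(p-1)<1-\frac pN$. There are a function $\varphi$ satisfying \eqref{phi} for some $\Lambda$ and a bounded weak solution of
\[
\partial_tv=\dv\big(|\nabla u|^{p-2}\nabla u\big),\qquad u=\varphi(v)\qquad\text{in }\R^{N+1}
\]
such that $u_*(0,0)<u^*(0,0)$. One may take $\varphi(\ell)=\min\{1,(\ell_+/c_1)^m\}$, for a suitable $c_1>0$, and
\begin{equation}\label{example}
u(x,t)=\min\bigg\{1,\Big(\frac{t_-}{|x|^p}\Big)^{\frac m{1-m(p-1)}}\bigg\}.
\end{equation}
There is also an example in which $\varphi$ is strictly increasing.
\end{Theorem}

\begin{Remark}
For $m=1$, the function \eqref{example} solves a Stefan problem with a single transition temperature. This problem is studied for $1<p<2$ by Henriques-Urbano \cite{HU}. The example shows that continuity of weak solutions, in the sense of Definition \ref{wksoldef}, cannot hold for it when $p<\frac{2N}{N+1}$. For $p=2$ and $N\geq3$, the theorem gives a bounded discontinuous solution of $\partial_tv=\Delta\varphi(v)$ with $\varphi$ a homeomorphism.
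\end{Remark}

We close the section with four auxiliary results. The first one follows from the Sobolev and H\"older inequalities.

\begin{Lemma}\label{Sobolev}
If $h\in W^{1,p}(\R^N)$ has compact support, then
\[
\|h\|_{L^{\frac N{N-1}}}\leq C\|\nabla h\|_{L^1}\quad\text{and}\quad\|h\|_{L^p}\leq C|\{h\neq0\}|^{\frac1N}\|\nabla h\|_{L^p}.
\]
\end{Lemma}

Throughout the article, $\psi(x)=(2-|x|)_+$. Boas-Straube \cite{BS} proved the weighted Poincar\'e inequality $\|h-h_{B_2}\|_{L^p(B_2)}\leq C\|\psi\nabla h\|_{L^p(B_2)}$, where $h_{B_2}$ is the mean value of $h$. It has the following consequence.

\begin{Lemma}\label{Poincare}
If $h\in W^{1,p}(B_2)$ vanishes on a set of measure at least $\alpha>0$, then
\[
\int_{B_2}|h|^p\,dx\leq C(N,p,\alpha)\int_{B_2}|\nabla h|^p\psi^p\,dx.
\]
\end{Lemma}

\begin{Lemma}\label{iteration}
Let $A,b\geq1$, and let $y_j\geq0$ satisfy $y_{j+1}\leq Ab^jy_j^{1+1/N}$. If $y_0\leq\frac13A^{-N}b^{-N^2}$, then $y_j\leq\exp\big(-(1+\frac1N)^j\big)$ for every $j$.
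\end{Lemma}

\begin{proof}
The numbers $z_j=A^Nb^{N^2+Nj}y_j$ satisfy $z_{j+1}\leq z_j^{1+1/N}$ and $z_0\leq\frac13$.
\end{proof}

\begin{Lemma}\label{ode}
Let $M\geq0$ be bounded and locally absolutely continuous on $(T_1,T_2)$, and let $\theta>0$ and $S\geq0$. Assume that $M(t)\leq S$ for almost every $t$ with $M'(t)\geq-\theta$. Then $M(t)\leq S$ whenever $t-T_1>\theta^{-1}\sup M$. If $T_1=-\infty$, or if $M$ vanishes near $T_1$, then $M\leq S$ everywhere.
\end{Lemma}

\begin{proof}
On a component of $\{M>S\}$ we have $M'<-\theta$ almost everywhere. Hence its left endpoint is $T_1$ and its length is at most $\theta^{-1}\sup M$.
\end{proof}

\section{Energy estimates}
Since no time derivative is assumed to exist, we start with a chain rule. The convexity argument is the one used by Alt-Luckhaus \cite{AL}.

\begin{Lemma}\label{chain}
Let $(u,v)$ be as in Definition \ref{wksoldef}, except that \eqref{structure} may be replaced by $F\in L^{p'}_{\mathrm{loc}}$. Let $g$ be monotone and Lipschitz continuous, and let $G'=-g\circ\varphi$. Then
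\[
\iint\Big(G(v)\partial_t\phi+F\cdot\nabla\big(g(u)\phi\big)-fg(u)\phi\Big)\,dz+\int_I\E_t\big(u,g(u)\phi\big)\,dt=0
\]
for every nonnegative Lipschitz function $\phi$ with compact support in $\Om\times I$.
\end{Lemma}

\begin{proof}
We may assume that $g$ is nonincreasing, so that $G$ is convex. For small $h\neq0$, the function $\Psi_h(t)=\frac1h\int_{t-h}^tg(u)\phi\,d\tau$ can be used in \eqref{wksol}, by \eqref{Ebound} and mollification. As $h\to0$, we have $\Psi_h\to g(u)\phi$ in $L^p(I;W^{1,p}(\Om))$. Hence all terms in \eqref{wksol} converge, and the limit of
\[
-\iint v\,\partial_t\Psi_h\,dz=\frac1h\iint\big(v(t+h)-v(t)\big)g(u(t))\phi(t)\,dz
\]
does not depend on the sign of $h$. By convexity,
\[
\big(v(t+h)-v(t)\big)g(u(t))\geq G(v(t))-G(v(t+h)).
\]
Taking $h>0$ shows that the limit is at least $\iint G(v)\partial_t\phi\,dz$. Taking $h<0$ gives the opposite inequality.
\end{proof}

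\begin{Lemma}\label{energy}
Let $(u,v)$ be a weak solution in $Q_1^-$, let $|k|\leq\Lambda$ and denote $w=(k-u)_+$. Let $0\leq\eta\leq1$ be a Lipschitz function on $Q_1^-$ that vanishes near the parabolic boundary, and let $E=\{w\eta>0\}$. Then
\[
\esssup_{-1<t<0}\int_{B_1}w^{1+\frac1m}\eta^p\,dx+\iint_{Q_1^-}|\nabla(w\eta)|^p\,dz
\leq C\big(1+\|\nabla\eta\|_\infty^p+\|\partial_t\eta\|_\infty\big)|E|.
\]
\end{Lemma}

\begin{proof}
Let $G(v)=\int_v^{\Lambda+1}(k-\varphi(\ell))_+\,d\ell$. By \eqref{phi}, the integrand is at least $\frac w2$ for $v\leq\ell\leq v+(\frac w{2\Lambda})^{1/m}$. Thus $cw^{1+1/m}\leq G(v)\leq Cw$. Lemma \ref{chain}, with $\eta^p$ multiplied by a cutoff function in time, gives for almost every $\tau$
\begin{align*}
\int_{B_1\times\{\tau\}}G(v)\eta^p\,dx
&=\iint\big(G(v)\partial_t\eta^p-fw\eta^p\big)\,dz+\iint F\cdot\nabla(w\eta^p)\,dz+\int\E_t(u,w\eta^p)\,dt\\
&=I_1+I_2+I_3,
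\end{align*}
where the time integrals are over $(-1,\tau)$.

\textbf{Estimate of $I_1$ and $I_2$:} By \eqref{bounds}, \eqref{structure} and Young's inequality,
\[
I_1+I_2\leq-c\iint|\nabla w|^p\eta^p\,dz+C\big(1+\|\nabla\eta\|_\infty^p+\|\partial_t\eta\|_\infty\big)|E|.
\]

\textbf{Estimate of $I_3$:} By symmetry, it is enough to consider pairs with $D=u(y)-u(x)\geq0$. For these, the factor multiplying $K$ is
\[
J=D^{p-1}\big(w(y)\eta(y)^p-w(x)\eta(x)^p\big).
\]
Since $w(y)\leq w(x)$, we have $J\leq0$ unless $w(y)>0$ and $\eta(y)>\eta(x)$. In that case $(y,t)\in E$ and $D=w(x)-w(y)$, so that
\[
J\leq-D^p\eta(y)^p+pD^{p-1}\eta(y)^{p-1}w(x)|\eta(x)-\eta(y)|\leq C|\eta(x)-\eta(y)|^p.
\]
By \eqref{kernel}, it follows that $I_3\leq C(1+\|\nabla\eta\|_\infty^p)|E|$. The claim follows by adding the estimates.
\end{proof}

\begin{Lemma}\label{DeGiorgi}
For every $\delta>0$ there is $\nu\in(0,1)$, depending only on $\delta,N,p,s,m,\Lambda$, with the following property. If $(u,v)$ is a weak solution in $Q_r^-(z_0)$, $r\leq1$, and $|\{u<k\}\cap Q_r^-(z_0)|\leq\nu|Q_r^-|$, then $u\geq k-\delta$ almost everywhere in $Q^-_{r/2}(z_0)$. The same holds for $-u$.
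\end{Lemma}

\begin{proof}
We may assume that $r=1$, $z_0=0$ and $-\Lambda\leq k-\delta<k\leq\Lambda$. Let
\[
k_j=k-\delta+2^{-j}\delta,\quad r_j=\tfrac12+2^{-j-1},\quad w_j=(k_j-u)_+,\quad A_j=\{u<k_j\}\cap Q_{r_j}^-.
\]
Let $\eta_j$ be a standard cutoff function for $Q_{r_j}^-$ with $\eta_j=1$ in $Q_{r_{j+1}}^-$. We have $w_j\geq2^{-j-1}\delta$ in $A_{j+1}$. By Lemmas \ref{energy} and \ref{Sobolev}, almost every time slice of $A_{j+1}$ satisfies
\[
|A_{j+1}(t)|\leq Cb^j|A_j|\quad\text{and}\quad|A_{j+1}(t)|^{1-\frac1N}\leq C2^j\int|\nabla(w_j\eta_j)|\,dx,
\]
where $b>1$ and $C$ also depends on $\delta$. Lemma \ref{energy} and H\"older's inequality give $\iint|\nabla(w_j\eta_j)|\,dz\leq Cb^j|A_j|$. Hence $|A_{j+1}|\leq Cb^j|A_j|^{1+1/N}$ with a larger $b$, and Lemma \ref{iteration} applies.
\end{proof}

The next lemma shows that blow-up limits are entire solutions, and that extreme values are not lost in the limit.

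\begin{Lemma}\label{compact}
Let $(u_n,v_n)$ be weak solutions in $Q_n$ whose data $\varphi_n,F_n,K_n,f_n$ satisfy \eqref{kernel}, \eqref{structure}, \eqref{phi} and \eqref{bounds} with the same $\Lambda$. Assume that $K_n\leq\kappa_n|x-y|^{-N-sp}$ and $|f_n|\leq\kappa_n$, where $\kappa_n\to0$. Along a subsequence, $\varphi_n\to\varphi$ locally uniformly, and there is an entire solution $(u,v)$ for $\varphi$ with the following properties.
\begin{enumerate}
\item[(i)] $u_n\to u$ strongly and $v_n\to v$ weakly in $L^q_{\mathrm{loc}}(\R^{N+1})$ for every $q<\infty$.
\item[(ii)] For every compactly supported Lipschitz function $\phi$ on $\R^N$, we have $\int v_n\phi\,dx\to\int v\phi\,dx$ locally uniformly in $t$.
\item[(iii)] If $u_*(z)>k$, there is $r>0$ such that $u_n\geq k$ almost everywhere in $Q_r(z)$ for all large $n$. The same holds for $-u$ and $-u_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
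By Lemma \ref{energy} with $k=\Lambda$, the sequences $\nabla u_n$ and $F_n$ are bounded in $L^p_{\mathrm{loc}}$ and $L^{p'}_{\mathrm{loc}}$, respectively. We pass to a subsequence along which $\varphi_n\to\varphi$ locally uniformly and $u_n,\nabla u_n,v_n,F_n$ converge weakly to $u,\nabla u,v,F$ on bounded sets. By \eqref{Ebound}, we have $\partial_tv=\dv F$. Moreover, the time derivatives of $\int v_n\phi\,dx$ are bounded in $L^{p'}_{\mathrm{loc}}(\R)$, which proves (ii).

Let $0\leq\phi\in C_c^\infty(\R^{N+1})$, and let $\rho_\delta$ be an even mollifier in $x$. The gradient bound gives, uniformly in $n$,
\[
\iint v_nu_n\phi\,dz=\iint(v_n*\rho_\delta)u_n\phi\,dz+O(\delta).
\]
By (ii), $v_n*\rho_\delta\to v*\rho_\delta$ pointwise and boundedly. Hence $\iint v_nu_n\phi\,dz\to\iint vu\phi\,dz$. Together with \eqref{phi}, this yields
\begin{equation}\label{minty}
c\iint|u_n-\varphi_n(v)|^{1+\frac1m}\phi\,dz\leq\iint(v_n-v)\big(u_n-\varphi_n(v)\big)\phi\,dz\to0.
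\end{equation}
Thus $u=\varphi(v)$ and (i) holds.

To verify \eqref{structure}, let $\Phi_n$ and $\Phi$ be the primitives of $\varphi_n$ and $\varphi$ that vanish at zero. Since
\[
0\leq\Phi_n(v_n)-\Phi_n(v)-\varphi_n(v)(v_n-v)\leq(v_n-v)\big(u_n-\varphi_n(v)\big),
\]
\eqref{minty} shows that $\Phi_n(v_n)\to\Phi(v)$ weakly. We apply Lemma \ref{chain} with $g(u)=u$, first to $(u_n,v_n)$ and then to $(u,v)$. By \eqref{Ebound},
\[
\iint F_n\cdot\nabla u_n\,\phi\,dz=\iint\big(\Phi_n(v_n)\partial_t\phi-u_nF_n\cdot\nabla\phi\big)\,dz+o(1)\to\iint F\cdot\nabla u\,\phi\,dz.
\]
Now \eqref{structure} passes to the limit by weak lower semicontinuity of its left-hand side.

Finally, if $u_*(z)>k$, there are $\delta>0$, $\rho\leq1$ and $z'$ such that $z\in Q_{\rho/2}^-(z')$ and $u\geq k+2\delta$ almost everywhere in $Q_\rho^-(z')$. By (i), $|\{u_n<k+\delta\}\cap Q_\rho^-(z')|\to0$. Thus (iii) follows from Lemma \ref{DeGiorgi}.
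\end{proof}

\section{Estimates for entire solutions}
In this section $(u,v)$ is an entire solution, normalized so that
\begin{equation}\label{normal}
u\geq0,\qquad\varphi(0)=0,\qquad\varphi(\ell)>0\text{ for every }\ell>0.
\end{equation}
The results are qualitative, and constants may also depend on $\varphi$ and on the solution. We reserve the letter $\ell$ for levels of $v$ and the letter $k$ for levels of $u$.

Let $g\geq0$ be nonincreasing and Lipschitz continuous on $[0,\infty)$, and of class $C^1$ with $g'<0$ on $\{g>0\}$. Let $G'=-g\circ\varphi$, and let $\eta\geq0$ be a compactly supported Lipschitz function on $\R^N$. By Lemma \ref{chain}, the function
\[
M(t)=\int G(v(x,t))\eta(x)^p\,dx
\]
has a locally absolutely continuous representative with $M'=\int F\cdot\nabla(g(u)\eta^p)\,dx$. By \eqref{structure} and Young's inequality,
\begin{equation}\label{diffineq}
M'(t)+c\int_{\{g(u)>0\}}|g'(u)||\nabla u|^p\eta^p\,dx\leq C\int_{\{g(u)>0\}}\frac{g(u)^p}{|g'(u)|^{p-1}}|\nabla\eta|^p\,dx
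\end{equation}
for almost every $t$, where $c$ and $C$ depend only on $p$ and $\Lambda$. Except in Lemma \ref{mass}, the function $g$ vanishes on $[k,\infty)$, where $k=\varphi(\ell_0)$ for some $\ell_0>0$, and we take
\[
G(v)=\int_v^{\ell_0}g(\varphi(\ell))\,d\ell.
\]
Then $G\geq0$, and $G(v)=0$ wherever $u\geq k$.

\begin{Lemma}\label{ice}
For every $\eta$ as above, $t\mapsto\int v_-\eta^p\,dx$ agrees almost everywhere with a nonincreasing function.
\end{Lemma}

\begin{proof}
Take $g(u)=(1-\frac uk)_+$. Then \eqref{diffineq} gives $M'\leq Ck^{p-1}\int|\nabla\eta|^p\,dx$. Where $v<0$, the function $\varphi$ vanishes on $[v,0]$, because $\varphi(v)=u\geq0$. Hence $v_-\leq G(v)\leq v_-+\ell_0$. The claim follows by letting $\ell_0\to0$.
\end{proof}

\emph{For the rest of this section we assume, in addition to \eqref{normal}, that $v\geq0$.} We consider two conditions on an interval $I=(T_1,T_2)$, where $k_0$ and $\alpha$ are positive constants:
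\begin{gather}
|\{u(\cdot,t)\geq k_0\}\cap B_2|\geq\alpha\quad\text{for almost every }t\in I,\label{H1}\\
T_1=-\infty,\quad\text{or}\quad u\geq k_0\text{ almost everywhere in }B_2\times(T_1,T_1+\tau)\text{ for some }\tau>0.\label{H2}
\end{gather}
Since $v$ is bounded and $\varphi>0$ on $(0,\infty)$, condition \eqref{H1} holds for some $k_0$ and $\alpha$ whenever
\begin{equation}\label{P}
P(t)=\int v(x,t)\psi(x)^p\,dx
\end{equation}
has a positive lower bound on $I$. Condition \eqref{H2} makes the last assertion of Lemma \ref{ode} applicable to $M$, as long as $k\leq k_0$ and $\eta$ vanishes outside $B_2$.

We begin with an estimate for a small negative power of the solution.

\begin{Lemma}\label{negpower}
Assume \eqref{H1}. There are $\sigma\in(0,1)$ and $C$, depending only on $N,p,\Lambda,\alpha$, with the following property. Let $0<\epsilon\leq k=\varphi(\ell_0)\leq k_0$, and define $M$ with $\eta=\psi$ and
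\begin{equation}\label{g}
g(u)=\big((u+\epsilon)^{1-p-\sigma}-(k+\epsilon)^{1-p-\sigma}\big)_+.
\end{equation}
Then, for almost every $t\in I$ with $M'(t)\geq-k^{-\sigma}$,
\[
\int_{B_2}(u(x,t)+\epsilon)^{-\sigma}\,dx\leq Ck^{-\sigma}.
\]
\end{Lemma}

\begin{proof}
Let $h=\big((u+\epsilon)^{-\sigma/p}-(k+\epsilon)^{-\sigma/p}\big)_+$. In the set $\{u<k\}$ we have
\[
|\nabla h|^p\leq C\sigma^p|g'(u)||\nabla u|^p\quad\text{and}\quad\frac{g(u)^p}{|g'(u)|^{p-1}}\leq C(u+\epsilon)^{-\sigma},
\]
with $C=C(p)$. Moreover, $(u+\epsilon)^{-\sigma}\leq2^p(h^p+k^{-\sigma})$ everywhere. By \eqref{H1}, Lemma \ref{Poincare} applies to $h$. At the times in question, \eqref{diffineq} therefore gives
\[
\int_{B_2}h^p\,dx\leq C\int_{B_2}|\nabla h|^p\psi^p\,dx\leq C\sigma^p\Big(\int_{B_2}h^p\,dx+k^{-\sigma}\Big),
\]
where $C$ is independent of $\sigma$. It remains to choose $\sigma$ with $C\sigma^p\leq\frac12$.
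\end{proof}

Next we show that the sublevel sets of $v$ shrink uniformly in time. The argument is modeled on \cite{CD}. Denote
\[
\mu_t(\ell)=\int_{\{v(\cdot,t)<\ell\}}\psi^p\,dx,\qquad Y(\ell,I)=\esssup_{t\in I}\mu_t(\ell),\qquad Y_0(I)=\lim_{\ell\to0+}Y(\ell,I).
\]

\begin{Lemma}\label{shrink}
Assume \eqref{H1}.
\begin{enumerate}
\item[(i)] If \eqref{H2} holds, then $Y_0(I)=0$.
\item[(ii)] If $\ell\varphi(\ell)^{1-p}\to0$ as $\ell\to0+$, then $Y_0(I')=0$ for every $I'=(T_1',T_2)$ with $T_1'>T_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\nu>0$. Let $\delta\in(0,1)$ be small, to be fixed in terms of $\nu$, and choose $\xi\in(0,1)$ with $\xi^m<\delta$. There are arbitrarily small $\ell_0>0$ with
\begin{equation}\label{doubling}
\varphi(\xi\ell_0)\leq\delta\varphi(\ell_0).
\end{equation}
Indeed, otherwise $0<\delta^j\varphi(\ell)\leq\varphi(\xi^j\ell)\leq\Lambda\xi^{jm}\ell^m$ for some $\ell>0$ and all $j$, which is impossible.

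For such an $\ell_0$, we apply Lemma \ref{negpower} with $\epsilon=\delta k$. For almost every $t\in I$ with $M'(t)\geq-k^{-\sigma}$, Chebyshev's inequality gives
\[
\mu_t(\xi\ell_0)\leq2^p|\{u(\cdot,t)\leq\delta k\}\cap B_2|\leq C\delta^\sigma\leq\nu,
\]
where the last inequality fixes $\delta$. Since $v\geq0$, Fubini's theorem gives
\[
M(t)=\int_0^{\ell_0}g(\varphi(\ell))\mu_t(\ell)\,d\ell.
\]
The function $g\circ\varphi$ is nonincreasing, so that $(0,\xi\ell_0)$ carries at least the fraction $\xi$ of the integral $G(0)=\int_0^{\ell_0}g(\varphi(\ell))\,d\ell>0$. Hence, at the same times,
\begin{equation}\label{Mbound}
M(t)\leq G(0)\Big(\nu+(1-\xi)\big(Y(\ell_0,I)-\nu\big)_+\Big).
\end{equation}

In case (i), let $I'=I$. By Lemma \ref{ode}, \eqref{Mbound} then holds for every $t\in I'$. The same is true in case (ii) when $\ell_0$ is small, because
\[
k^\sigma\sup M\leq Ck^\sigma\ell_0(\delta k)^{1-p-\sigma}=C\delta^{1-p-\sigma}\ell_0\varphi(\ell_0)^{1-p}\to0\quad\text{as }\ell_0\to0.
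\]
We insert $G(\ell)\mu_t(\ell)\leq M(t)$ in \eqref{Mbound}. Then we let first $\ell\to0$, and afterwards $\ell_0\to0$ subject to \eqref{doubling}. This gives
\[
\big(Y_0(I')-\nu\big)_+\leq(1-\xi)\big(Y_0(I)-\nu\big)_+.
\]
In case (i), it follows that $Y_0(I)\leq\nu$. In case (ii), we use this inequality $j$ times, for intervals whose left endpoints increase from $T_1$ to $T_1'$. Since $\xi$ does not depend on the interval, letting $j\to\infty$ gives $Y_0(I')\leq\nu$. As $\nu$ was arbitrary, the proof is complete.
\end{proof}

Once a sublevel set is small at all times, the next one is exponentially small. Denote
\[
y(\ell,r)=\esssup_{t\in I}|\{v(\cdot,t)<\ell\}\cap B_r|.
\]

\begin{Lemma}\label{agmon}
Assume \eqref{H2}. Let $0<\ell_1<\ell_0$, $k=\varphi(\ell_0)\leq k_0$ and $0<r<R\leq2$. If $y=y(\ell_0,R)>0$, then
\[
y(\ell_1,r)\int_{\ell_1}^{\ell_0}\big(k-\varphi(\ell)\big)\,d\ell
\leq\frac{\ell_0ky}{\exp\big(c(R-r)y^{-1/N}\big)-1}\leq\frac{\ell_0k}{c(R-r)}\,y^{1+\frac1N},
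\]
where $c=c(N,p,\Lambda)$.
\end{Lemma}

\begin{proof}
For $\lambda>0$ to be chosen, let
\[
X=\exp\big(\lambda(R-r)\big)-1\quad\text{and}\quad\eta(x)=\min\big\{X,\exp\big(\lambda(R-|x|)_+\big)-1\big\}.
\]
Then $\eta=X$ in $B_r$, $\eta=0$ outside $B_R$ and $|\nabla\eta|\leq\lambda(\eta+1)$. We take $g(u)=w=(k-u)_+$. Since $\{w>0\}\subset\{v<\ell_0\}$, the set $\{w(\cdot,t)>0\}\cap B_R$ has measure at most $y$ for almost every $t\in I$. If, in addition, $M'(t)\geq-\lambda^pk^py$, then Lemma \ref{Sobolev} and \eqref{diffineq} give
\[
\int(w\eta)^p\,dx\leq Cy^{\frac pN}\int|\nabla(w\eta)|^p\,dx\leq C_1y^{\frac pN}\lambda^p\Big(\int(w\eta)^p\,dx+k^py\Big).
\]
We choose $\lambda=cy^{-1/N}$ so that $C_1y^{p/N}\lambda^p=\frac12$. Then $\int(w\eta)^p\,dx\leq k^py$, and H\"older's inequality gives $\int w\eta\,dx\leq ky$. Since $v\geq0$, we have $G(v)\leq\ell_0w$. Therefore
\[
M(t)\leq\ell_0X^{p-1}ky.
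\]
By Lemma \ref{ode}, this bound holds for every $t\in I$. On the other hand, we have $M(t)\geq X^pG(\ell_1)|\{v(\cdot,t)<\ell_1\}\cap B_r|$ for almost every $t$, and the claim follows.
\end{proof}

We can now prove our substitute for the weak Harnack inequality. It holds for all $p>1$ and $0<m\leq1$.

\begin{Lemma}\label{positivity}
If \eqref{H1} and \eqref{H2} hold, then $\essinf_{B_{1/2}\times I}u>0$.
\end{Lemma}

\begin{proof}
If $y(\ell,r)=0$ for some $\ell>0$ and $r\geq\frac12$, there is nothing to prove, so we exclude this case.

\textbf{Step 1:} We show that it is enough to prove
\begin{equation}\label{lograte}
\liminf_{\ell\to0+}y(\ell,1)\,|\log\varphi(\ell)|^N=0.
\end{equation}
Let $\ell_0\in(0,1)$ be small and $k=\varphi(\ell_0)$. Let $r_j=\frac12+2^{-j-1}$. Choose $\ell_0>\ell_1>\dots>0$ with $\varphi(\ell_j)=r_jk$, and denote $y_j=y(\ell_j,r_j)$. By \eqref{phi},
\[
\int_{\ell_{j+1}}^{\ell_j}\big(\varphi(\ell_j)-\varphi(\ell)\big)\,d\ell\geq c(2^{-j}k)^{1+\frac1m}.
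\]
Thus Lemma \ref{agmon} gives, with $b=2^{2+1/m}$,
\[
y_1\leq\frac{Ck^{-1/m}}{\exp\big(cy_0^{-1/N}\big)-1}\quad\text{and}\quad y_{j+1}\leq Ck^{-\frac1m}b^jy_j^{1+\frac1N}.
\]
By Lemma \ref{iteration}, there is $c_2>0$, independent of $k$, such that $y_1\leq c_2k^{N/m}$ implies $y_j\to0$. If \eqref{lograte} holds, there are arbitrarily small $\ell_0$ with $cy_0^{-1/N}\geq\frac{N+2}m|\log k|$. For these we have $y_1\leq Ck^{(N+1)/m}$, which is at most $c_2k^{N/m}$ when $k$ is small. Since $\{u<\frac k2\}\subset\{v<\ell_j\}$ for every $j$, we conclude that $u\geq\frac k2$ almost everywhere in $B_{1/2}\times I$.

It remains to prove \eqref{lograte}. For small $\epsilon>0$, let $\beta(\epsilon)=\max\{\ell:\varphi(\ell)\leq\epsilon\}$. Then $\varphi(\beta(\epsilon))=\epsilon$, and $\beta(\epsilon)\to0$ as $\epsilon\to0$ by \eqref{normal}. Let $\sigma$ be as in Lemma \ref{negpower}.

\textbf{Step 2:} Assume that
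\begin{equation}\label{slow}
\beta(\epsilon)-\beta(\tfrac\epsilon2)\geq\epsilon^{\frac\sigma2}\quad\text{for arbitrarily small }\epsilon>0.
\end{equation}
We fix $\ell_0>0$ with $k=\varphi(\ell_0)\leq k_0$, and use \eqref{g} with $\epsilon$ as in \eqref{slow}. We have
\[
G(v)\leq\ell_0g(u)\leq\ell_0\epsilon^{1-p}(u+\epsilon)^{-\sigma}.
\]
By Lemmas \ref{negpower} and \ref{ode}, $M\leq C\epsilon^{1-p}$ in $I$, with $C$ independent of $\epsilon$. In the set $\{v<\beta(\frac\epsilon2)\}$ we have, for small $\epsilon$,
\[
G(v)\geq\big(\beta(\epsilon)-\beta(\tfrac\epsilon2)\big)g(\epsilon)\geq c\,\epsilon^{1-p-\frac\sigma2}.
\]
Since $\psi\geq1$ in $B_1$, it follows that $y(\beta(\frac\epsilon2),1)\leq C\epsilon^{\sigma/2}$. This proves \eqref{lograte}.

\textbf{Step 3:} Assume that \eqref{slow} fails. Summing a geometric series gives $\beta(\epsilon)\leq C\epsilon^{\sigma/2}$ for small $\epsilon$, and hence $\varphi(\ell)\geq c\ell^{2/\sigma}$ for small $\ell>0$. Let $\xi=4^{-1/m}$ and $a_n=\varphi(\xi^n)$. For large $n$,
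\begin{equation}\label{an}
c\,\xi^{\frac{2n}\sigma}\leq a_n\leq\Lambda4^{-n}.
\end{equation}
We call $n$ good if $a_{n+1}\leq\frac12a_n$. If none of $n,\dots,n'-1$ is good, then $2^{-n'}a_n\leq a_{n'}\leq\Lambda4^{-n'}$, and \eqref{an} gives $n'\leq Cn$. Consequently, there are a constant $L$ and good indices $n_j$ with
\[
n_j+2\leq n_{j+1}\leq Ln_j,\qquad j=0,1,2,\dots,
\]
where $n_0$ can be taken arbitrarily large. For a good index $n$,
\[
\int_{\xi^{n+2}}^{\xi^n}\big(a_n-\varphi(\ell)\big)\,d\ell\geq\tfrac12(\xi-\xi^2)\,\xi^na_n.
\]
By Lemma \ref{agmon}, the numbers $y_j=y(\xi^{n_j},1+2^{-j-1})$ therefore satisfy $y_{j+1}\leq C2^jy_j^{1+1/N}$, with $C$ independent of $n_0$. Since $\psi\geq\frac12$ in $B_{3/2}$, Lemma \ref{shrink}(i) shows that $y_0\to0$ as $n_0\to\infty$. We fix $n_0$ so large that Lemma \ref{iteration} applies. Together with \eqref{an}, it gives
\[
y(\xi^{n_j},1)\,|\log a_{n_j}|^N\leq C(L^jn_0)^N\exp\big(-(1+\tfrac1N)^j\big)\to0\quad\text{as }j\to\infty.
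\]
This proves \eqref{lograte} also in this case.
\end{proof}

The following lemma excludes extinction. Its proof adapts the gradient estimate behind the $L^1$ Harnack inequality for singular equations, see DiBenedetto-Gianazza-Vespri \cite{DGV}.

\begin{Lemma}\label{mass}
Assume \eqref{range}. If $\int v(x,t_1)\phi(x)\,dx=0$ for every compactly supported Lipschitz function $\phi$, then $v=0$ almost everywhere in $\R^N\times(-\infty,t_1)$.
\end{Lemma}

\begin{proof}
Choose $\gamma\in(0,1)$ with $1-\frac pN\leq\gamma\leq m(p-1)$. Since $v$ is bounded, we have $u^{p-1}\leq Cv^\gamma$. Choose $0<\vartheta<p-1$ with $(1+\vartheta)\gamma\leq1$. Fix a bounded interval $J=(t_0,t_1)$, on whose length the constants may depend. For $R\geq1$, denote
\[
S=(B_{4R}\setminus B_{R/2})\times J\quad\text{and}\quad S'=(B_{2R}\setminus B_R)\times J.
\]

We use \eqref{diffineq} with $g(u)=(u+\epsilon)^{-\vartheta}$, $G(v)=-\int_0^vg(\varphi(\ell))\,d\ell$ and a cutoff function $\eta$ between the two annuli with $|\nabla\eta|\leq\frac CR$. Since $-\epsilon^{-\vartheta}v\leq G(v)\leq0$, we have $M(t_0)\leq0=M(t_1)$. Integration over $J$ gives
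\[
\iint_{S'}(u+\epsilon)^{-1-\vartheta}|\nabla u|^p\,dz\leq\frac C{R^p}\iint_S(u+\epsilon)^{p-1-\vartheta}\,dz.
\]
We apply H\"older's inequality, let $\epsilon\to0$ and then use Jensen's inequality. This gives
\[
\fint_{S'}|\nabla u|^{p-1}\,dz
\leq\frac C{R^{p-1}}\Big(\fint_Su^{p-1-\vartheta}\,dz\Big)^{\frac1{p'}}\Big(\fint_Su^{(1+\vartheta)(p-1)}\,dz\Big)^{\frac1p}
\leq\frac C{R^{p-1}}\Big(\fint_Sv\,dz\Big)^\gamma.
\]
Next we test the equation on $(t,t_1)$ with a cutoff function between $B_R$ and $B_{2R}$. For almost every $t\in J$, we obtain
\[
\int_{B_R}v(x,t)\,dx\leq\frac CR\iint_{S'}|\nabla u|^{p-1}\,dz\leq CR^{N-p-N\gamma}\Big(\iint_Sv\,dz\Big)^\gamma.
\]
The exponent of $R$ is nonpositive. Thus $V(R)=\iint_{B_R\times J}v\,dz$ satisfies
\begin{equation}\label{V}
V(R)\leq C\big(V(4R)-V(\tfrac R2)\big)^\gamma\quad\text{for }R\geq1,
\end{equation}
with $C\geq1$. By iteration, $V(R)\leq C^{1/(1-\gamma)}V(4^jR)^{\gamma^j}$. Since $V(R)\leq CR^N$, letting $j\to\infty$ shows that $V$ is bounded. As $V$ is nondecreasing, the right-hand side of \eqref{V} tends to zero as $R\to\infty$. Hence $V=0$.
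\end{proof}

The last lemma of this section states that positivity at a point is never lost.

\begin{Lemma}\label{retention}
Assume \eqref{range}. If $u_*(0,t_0)>0$, then $u_*(0,t)>0$ for every $t>t_0$.
\end{Lemma}

\begin{proof}
By Remark \ref{scaling}, we may assume that $t_0=0$ and that $u$ has a positive lower bound in $Q_2$. Then $P(0)>0$, where $P$ is given by \eqref{P}. If $P>0$ on $[0,T_2]$, then \eqref{H1} and \eqref{H2} hold for $I=(0,T_2)$ with some $k_0$ and $\alpha$, and Lemma \ref{positivity} gives
\begin{equation}\label{before}
\essinf_{B_{1/2}\times(0,T_2)}u>0.
\end{equation}
It is therefore enough to show that $P$ has no zero in $(0,\infty)$. Suppose that $t_1$ is its first zero.

\textbf{Case 1:} There are $c_0>0$ and positive $\ell_n\to0$ with $\ell_n\geq c_0k_n^{p-1}$, where $k_n=\varphi(\ell_n)$. Define $G_n$ and $M_n$ with $g(u)=(2k_n-u)_+$ and $\eta=(\frac12-|x|)_+$. By \eqref{diffineq}, $M_n'\leq Ck_n^p$. Let $0<T_2<t_1$. By \eqref{before}, $M_n(T_2)=0$ for large $n$. Since $G_n$ is Lipschitz continuous, $v\geq0$ and $P(t_1)=0$, we have $M_n(t_1)=G_n(0)\int\eta^p\,dx$. Moreover, $G_n(0)\geq k_n\ell_n\geq c_0k_n^p$. Hence
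\[
c_0\int\eta^p\,dx\leq C(t_1-T_2),
\]
which is false for $T_2$ close to $t_1$.

\textbf{Case 2:} $\ell\varphi(\ell)^{1-p}\to0$ as $\ell\to0+$. By Lemma \ref{mass}, there is $R\geq1$ such that $\int v(x,t)\psi(x/R)^p\,dx$ is positive at $t=t_1$, and hence near $t_1$. After rescaling by $R$, condition \eqref{H1} holds on an interval around $t_1$. By Lemma \ref{shrink}(ii), there is $\ell>0$ such that, in the original variables, $|\{v(\cdot,t)\geq\ell\}\cap B_1|\geq\frac12|B_1|$ for almost every $t$ near $t_1$. This contradicts $P(t_1)=0$.
\end{proof}

\section{Proofs of the main results}
\textbf{Proof of Theorem \ref{mainthm}:} By Remark \ref{scaling}, we may assume that $R=1$ and $z_0=0$. Let $\omega(r)$ be the supremum of $\essosc_{Q_r}u$ over all data and all weak solutions in $Q_1$ that satisfy the hypotheses. Then $\omega$ is nondecreasing and $\omega\leq2\Lambda$. Suppose, for a contradiction, that $\omega(r)>\omega_0>0$ for every $r$.

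\textbf{Step 1: Blow-up.} For $n\geq2$, choose a solution whose oscillation over $Q_{n^{-2n}}$ is at least $\omega_0$. For some $j\in\{0,\dots,n-1\}$, its oscillations over $Q_{n^{-2j}}$ and $Q_{n^{-2j-2}}$ differ by at most $\frac{2\Lambda}n$. Rescaling by $n^{-2j-1}$ gives a solution $(u_n,v_n)$ in $Q_n$ with
\[
\essosc_{Q_{1/n}}u_n\geq\omega_0,\qquad
\essinf_{Q_{1/n}}u_n\leq\essinf_{Q_n}u_n+\frac{2\Lambda}n,\qquad
\esssup_{Q_{1/n}}u_n\geq\esssup_{Q_n}u_n-\frac{2\Lambda}n.
\]
By Remark \ref{scaling}, Lemma \ref{compact} applies with $\kappa_n=\Lambda n^{sp-p}$. We may assume that the infima and suprema of $u_n$ over $Q_n$ converge. By parts (i) and (iii) of that lemma, and after subtracting a constant from $u$, we obtain an entire solution and a number $d\geq\omega_0$ with
\begin{equation}\label{extreme}
0\leq u\leq d,\qquad u_*(0,0)=0,\qquad u^*(0,0)=d.
\end{equation}
Since $v$ is bounded and $\varphi$ is continuous, $\varphi$ attains the values $0$ and $d$. By adding a constant to $v$, we arrange that the largest zero of $\varphi$ is $0$, so that \eqref{normal} holds.

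From now on $\varphi$ is fixed. We will replace $(u,v)$ several times by a limit of its dilations or translations, using Lemma \ref{compact}. The inequalities $0\leq u\leq d$ are preserved. By part (iii), if $(u_n)_*(z)=0$ for all large $n$, then the limit satisfies $u_*(z)=0$. The same is true of the relation $u^*(z)=d$.

\textbf{Step 2: Both extreme values are attained along a half-line.} Let $(\bar u,\bar v)$ be a limit of the dilations $(u,v)(x/n,t/n^p)$. It satisfies \eqref{extreme}, and we claim that
\begin{equation}\label{axis}
\bar u_*(0,t)=0\quad\text{and}\quad\bar u^*(0,t)=d\quad\text{for every }t<0.
\end{equation}
If $u_*(0,t)=0$ for every $t<0$, the first relation is inherited by the limit. Otherwise $u_*(0,t_0)>0$ for some $t_0<0$. Then $v_-=0$ in a neighborhood of $(0,t_0)$. By Lemma \ref{ice}, $v_-=0$ in $B_r\times(t_0,\infty)$ for some $r>0$. This set is a neighborhood of the origin, and hence $\bar v\geq0$ almost everywhere in $\R^{N+1}$. Since $\bar u_*(0,0)=0$, Lemma \ref{retention} gives the first relation in \eqref{axis}.

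The second relation follows by applying the same argument to $(d-u,\ell^*-v)$, where $\ell^*$ is the smallest solution of $\varphi(\ell^*)=d$.

\textbf{Step 3: Removal of the latent heat.} We now write $(u_n,v_n)(x,t)=(\bar u,\bar v)(x,t-n)$, and denote a limit of this sequence by $(u,\hat v)$. By \eqref{axis},
\begin{equation}\label{line}
u_*(0,t)=0\quad\text{and}\quad u^*(0,t)=d\quad\text{for every }t\in\R.
\end{equation}
Along a further subsequence, $(v_n)_-$ converges weakly-$*$ to a bounded function $\chi$. By Lemma \ref{ice}, $\int\bar v_-\eta^p\,dx$ has an essential limit as $t\to-\infty$ for every $\eta$. Hence $\chi$ does not depend on $t$. The functions $(v_n)_+$ converge weakly-$*$ to $v=\hat v+\chi\geq0$, and $\partial_tv=\partial_t\hat v$.

By \eqref{normal}, $u_n=\varphi((v_n)_+)$. Since $u_n$ converges strongly, we have for every bounded cylinder $Q$
\[
c\iint_Q|u_n-\varphi(v)|^{1+\frac1m}\,dz\leq\iint_Q\big((v_n)_+-v\big)\big(u_n-\varphi(v)\big)\,dz\to0.
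\]
Thus $u=\varphi(v)$. We have found an entire solution $(u,v)$ that satisfies \eqref{normal}, \eqref{line} and $v\geq0$.

\textbf{Step 4: Conclusion.} Let $P$ be given by \eqref{P}. If $\inf_\R P>0$, then \eqref{H1} and \eqref{H2} hold for $I=\R$. Lemma \ref{positivity} then contradicts the first relation in \eqref{line}.

Hence $P(t_n)\to0$ for some sequence $(t_n)$. We replace $(u,v)$ by a limit of the translations $(u,v)(x,t+t_n)$. This limit still satisfies \eqref{line} and $v\geq0$, and $P(0)=0$ by Lemma \ref{compact}(ii). Let $(\tilde u,\tilde v,\tilde F)$ be equal to $(u,v,F)$ for $t>0$ and to zero for $t\leq0$. Since $\varphi(0)=0$ and $P(t)\to0$ as $t\to0$, this is a weak solution in $B_2\times\R$ with $K=0$ and $f=0$. For $0<\tau<1$,
\[
|\{\tilde u>0\}\cap Q_1^-(0,\tau)|\leq\tau|Q_1^-|.
\]
If $\tau$ is small, Lemma \ref{DeGiorgi} applied to $-\tilde u$ gives $u\leq\frac d2$ almost everywhere in $B_{1/2}\times(0,\tau)$. This contradicts the second relation in \eqref{line}.

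We conclude that $\omega(r)\to0$ as $r\to0$. In particular, every weak solution satisfies $u_*=u^*$ in $\Om\times(0,T)$, and this function is a continuous representative of $u$. \qed

\medskip
\textbf{Proof of Theorem \ref{sharpthm}:} We cut off the classical unbounded separable solution of the subcritical fast diffusion equation, see V\'azquez \cite{Vaz} for $p=2$, and let a latent heat supply the outgoing flux. Denote
\[
\gamma=\frac p{1-m(p-1)}\quad\text{and}\quad a=m\gamma.
\]
The hypothesis gives $p<\gamma<N$. Note also that $(a+1)(p-1)=\gamma-1$. Let $H$ be a nondecreasing function with $H=0$ on $[0,1]$ and $H(r)=a^{p-1}r^{N-\gamma}$ for $r\geq2$. Define
\[
U(r)=\int_r^\infty\big(\rho^{1-N}H(\rho)\big)^{\frac1{p-1}}\,d\rho\quad\text{and}\quad V(r)=p\int_{(r,\infty)}\rho^{-N}\,dH(\rho).
\]
Both functions are bounded and nonincreasing, and they are constant on $[0,1)$. For $r\geq2$,
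\begin{equation}\label{profile}
U(r)=r^{-a}\quad\text{and}\quad V(r)=c_1r^{-\gamma},\qquad c_1=\frac{pa^{p-1}(N-\gamma)}\gamma.
\end{equation}

For $t<0$, let $r=|x|(-t)^{-1/p}$, $u=U(r)$ and $v=V(r)$. For $t\geq0$, let $u=v=0$. In the sense of distributions in $\{t<0\}$,
\[
\partial_tv=\frac{rV'(r)}{p(-t)}=-\frac{r^{1-N}H'(r)}{-t}=\dv\big(|\nabla u|^{p-2}\nabla u\big).
\]
Since $rU'(r)$ is bounded, we have $|\nabla u|\leq C|x|^{-1}$. As $p<N$, it follows that $\nabla u\in L^p_{\mathrm{loc}}(\R^{N+1})$. Moreover, $v(\cdot,t)\to0$ in $L^1_{\mathrm{loc}}(\R^N)$ as $t\to0$. Hence the equation holds in all of $\R^{N+1}$. We have $u=U(0)>0$ in $\{|x|^p<-t\}$ and $u=0$ in $\{t>0\}$, so that $u_*(0,0)<u^*(0,0)$.

It remains to choose $H$ so that $U=\varphi(V)$. First let $H(r)=a^{p-1}r^{N-\gamma}$ for all $r>1$. Then \eqref{profile} holds for $r>1$, while $U=1$ and $V=c_1+pa^{p-1}$ for $r<1$. Thus $U=\min\{1,(V/c_1)^m\}$, and $u$ is given by \eqref{example}.

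Next let $H$ be continuous, and affine on $[1,2]$. Then $U$ and $V$ are continuous, and strictly decreasing on $[1,\infty)$. Hence $U=\varphi(V)$ for a strictly increasing function $\varphi$ on $[0,V(1)]$. By \eqref{profile}, $\varphi(\ell)=(\ell/c_1)^m$ on $[0,V(2)]$. Since $U'/V'$ is bounded on $(1,2)$, the function $\varphi$ is Lipschitz continuous on $[V(2),V(1)]$. It therefore extends to an increasing homeomorphism of $\R$ that satisfies \eqref{phi}. \qed

\end{document}
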